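\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ACA}{\mathsf{ACA}_0}
\newcommand{\KP}{\mathsf{KP}}
\newcommand{\CA}{\text{-}\mathrm{CA}}
\newcommand{\BI}{\mathrm{BI}}
\newcommand{\WO}{\mathrm{WO}}
\newcommand{\TK}{\mathsf{K}}
\newcommand{\TZ}{\mathsf{Z}}
\newcommand{\TB}{\mathsf{B}}
\newcommand{\low}{\mathrm{low}}
\newcommand{\high}{\mathrm{high}}
\newcommand{\side}{\mathrm{side}}

\title{An ordinal analysis of finitely many $\Sigma_n$-stable ordinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the proof-theoretic ordinals of set theories with finitely many transitive sets $M\prec_{\Sigma_n}V$, with and without Foundation and Collection, and of the corresponding systems of parameter-free $\Sigma^1_{n+1}$-comprehension. Each is the ordinal of one explicit Bashicu matrix.
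\end{abstract}

\section{Introduction}

This paper determines the proof-theoretic ordinals of set theories in which finitely many transitive sets are $\Sigma_n$-elementary in the universe.

One $\Sigma_1$-elementary set was treated by M.~Rathjen \cite{Ra} over $\KP i$ and by T.~Arai \cite{A1,A2} over $\KP\ell^r$. The main theorem of \cite{A1} states that $\KP\ell^r+(M\prec_{\Sigma_1}V)$ and $\Sigma^{1-}_2\CA+\Pi^1_1\CA_0$ have the same ordinal, denoted there by $\psi_\Omega(\Omega_{\mathbb S+\omega})$. Arai went on to $\Pi_N$-Collection in \cite{A3}. These works rest on collapsing functions and cut elimination, and our proofs are independent of them. Our notations come from the matrix system of Bashicu, whose well-foundedness was proved by R.~Hunter \cite{Hu}.

The theory $\KP\ell^r$ \cite{Ja} is $\KP\omega$ without Collection, with Foundation for $\Delta_0$-formulas only, and with the axiom that every set belongs to an admissible set. Here admissible means a transitive model of $\KP\omega$. For second order arithmetic we follow \cite{Si}. A \emph{$\beta_k$-model} is a countable coded $\omega$-model for which $\Sigma^1_k$-formulas with parameters in it are absolute. $\BI$ is the full schema of bar induction.

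\begin{definition}
Let $n\ge1$ and $m\ge0$.
\begin{enumerate}
\item $\TK(n,m,0)$ is $\KP\ell^r+\Sigma_{n-1}$-Separation with non-empty transitive sets $M_1\in\dots\in M_m$ such that each $M_i\prec_{\Sigma_n}V$. Adding Foundation for all formulas gives $\TK(n,m,1)$. Adding $\Sigma_n$-Collection as well gives $\TK(n,m,2)$.
\item Let $J(Z)$ be the complete $\Sigma^1_{n+1}(Z)$ set of numbers. For $e=0,1,2$, the theory $\TZ(n,m,e)$ adds the axiom `$J^m(\emptyset)$ exists' to $\Pi^1_n\CA_0$, $\Pi^1_n\CA+\BI$, $\Delta^1_{n+1}\CA+\BI$, respectively. For $m=1$ the axiom is parameter-free comprehension $\Sigma^{1-}_{n+1}\CA$.
\item $\TB(n,m,0)$ is $\ACA$ with two axioms: every set belongs to a $\beta_n$-model, and there are $\beta_{n+1}$-models $W_1\in\dots\in W_m$. For every $e>0$, $\TB(n,m,e)$ adds $\BI$ and the schema that each true $\Pi^1_{n+e}$-formula holds in a $\beta_n$-model containing its parameters.
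\end{enumerate}
\end{definition}

Thus $\TK(1,1,0)$ and $\TZ(1,1,0)$ are Arai's theories, while $\TK(1,1,2)$ and $\TZ(1,1,2)$ are Rathjen's.

\begin{proposition}\label{red}
Let $e\le2$. For second order theorems we have $\TZ(n,m,e)\subset\TK(n,m,e)\subset\TB(n,m,e)$, and the three theories prove the same $\Sigma^1_3$-sentences. When $n=1$ they prove the same second order sentences.
\end{proposition}

Matrices are written as lists of columns, here with $n+2$ entries each. Let
\[A(n,m,0)=(0,\dots,0)(1,\dots,1)\cdots(m+1,\dots,m+1).\]
For $e>0$, the matrix $A(n,m,e)$ consists of the columns $(c,\dots,c)$ for $0\le c\le m$, then $(m+j,m+1,\dots,m+1)$ for $1\le j\le e$, and finally
\[(m+e+1,m+1,0,\dots,0)(m+e+2,m+2,0,\dots,0).\]
The expansions $A[i]$ of a matrix $A$ and its ordinal $o(A)$ are defined in section \ref{ord}. In the next three theorems $A=A(n,m,e)$.

\begin{theorem}\label{up}
Let $\psi$ be a true $\Sigma^1_1$-sentence. If $\TB(n,m,e)+\psi$ proves $\WO(\prec)$ for a computable ordering $\prec$, then $\prec$ has type at most $\omega^{1+o(A)}$.
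\end{theorem}

\begin{theorem}\label{wf}
For each $i$, $\TB(n,m,e)$ proves that no infinite sequence of expansions starts from $A[i]$.
\end{theorem}

Let $|T|$ be the supremum of the types of the provable computable well-orderings of $T$. Let $\Omega=\omega_1^{CK}$, and let $|T|_{\Sigma_1^\Omega}$ be the least $\alpha$ such that $L_\alpha\models\theta$ for every $\Sigma_1$-sentence $\theta$ with $T\vdash\theta^{L_\Omega}$.

\begin{theorem}\label{main}
For all $n\ge1$ and $m,e\ge0$ we have $|\TB(n,m,e)|=o(A)$. For $e\le2$,
\[o(A)=|\TZ(n,m,e)|=|\TK(n,m,e)|_{\Sigma_1^\Omega}.\]
\end{theorem}

For a single stable ordinal the matrices are as follows.
\[
\begin{array}{ll}
\KP\ell^r+(M\prec_{\Sigma_1}V)&(0,0,0)(1,1,1)(2,2,2)\\
\KP\ell+(M\prec_{\Sigma_1}V)&(0,0,0)(1,1,1)(2,2,2)(3,2,0)(4,3,0)\\
\KP i+(M\prec_{\Sigma_1}V)&(0,0,0)(1,1,1)(2,2,2)(3,2,2)(4,2,0)(5,3,0)
\end{array}
\]
For the third theory we know of no earlier proof of a matching lower bound. An informal estimate reported in \cite{Hu} associates the first matrix with $\Sigma_1$-elementary chains of every finite length. By Theorem \ref{main} one stable set already reaches it, and each further stable set adds a column. For $n=1$ and $m=0$, the case $e=0$ is the known analysis of two-row matrices, cf.~\cite{Hu}, and some cases with $e>0$ occur in informal tables of the googology community.

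We do not compare our notations directly with those of \cite{A1}. We also leave open the exact ordinals of the subtheories $T_N$ of \cite{A1}, and of $\Sigma^{1-}_{n+1}\CA$ over bases weaker than $\Pi^1_n\CA_0$.

The paper is arranged as follows. In section \ref{ord} a matrix is read as a finite pattern of relations $<_k$, which stand for $\Sigma^1_k$-elementarity between models. Some points are \emph{marked}. A marked point stands for one more quantifier over an earlier model, and has no model of its own. This device makes the bounds exact in the presence of $\BI$ and reflection.

In section \ref{upper} each pattern $P$ gets a theory $T_P$, with one use of the $\omega$-rule per point. We reduce the consistency of $T_P$ to that of the theories $T_{P[i]}$. The lowest case of this reduction is a form of Beklemishev's reduction property \cite{Be}, proved with existentially closed models in the spirit of \cite{Av}.

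Section \ref{lower} proves Theorem \ref{wf}. We reflect blocks of models as Hunter reflects blocks of ordinals, and exclude infinite descent by the second incompleteness theorem, following Pakhomov and Walsh \cite{PW}. Section \ref{last} proves Proposition \ref{red} and Theorem \ref{main}.

From now on $n,m,e$ are fixed and dropped from $A,\TB,\TK,\TZ$. We write IH for the induction hypothesis.

\section{Ordinals for finitely many stable ordinals}\label{ord}

\subsection{Patterns and expansions}

The following structures are close to Carlson's patterns of resemblance \cite{Ca}.

\begin{definition}
A \emph{pattern} is a finite linear order $(P,<)$ with transitive relations ${<}={<_{-1}}\supset{<_0}\supset{<_1}\supset\cdots$ such that $<_{n+2}$ is empty and, for $l\ge0$,
\begin{equation}\label{pat}
x<_ly\ \ \&\ \ x<z<_{l-1}y\ \Longrightarrow\ x<_lz .
\end{equation}
The \emph{$l$-parent} $p_l(y)$ is the last $x<_ly$, if there is one. The $x<_0y$ are the \emph{ancestors} of $y$. We write $P|y$ for the initial segment ending with $y$, and $P^-$ for $P$ without its last point.
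\end{definition}

The matrix of $P$ has one column for each point $y$, whose $l$-th entry is the number of $x<_ly$. It determines $P$: by (\ref{pat}), $p_l(y)$ is the last $x<_{l-1}y$ whose $l$-th entry is smaller than that of $y$.

\begin{definition}\label{exp}
Let $w$ be the last point of $P$. If $w$ has no ancestor, put $P[i]=P^-$ for all $i$. Otherwise let $k$ be the largest number such that $r=p_k(w)$ exists, and let $G=\{x:x<r\}$ and $B=[r,w)$. Then
\[P[i]=G\,B_0\,B_1\cdots B_i,\]
where $B_h=\{x_h:x\in B\}$ is a copy of $B$. We set $x_h=x$ for $x\in G$. Each $G\cup B_h$ carries the relations of $P^-$. For $x,y\in B$ and $h<h'$,
\[x_h<_ly_{h'}\ :\Longleftrightarrow\ l<k\ \ \&\ \ x<_lw\ \ \&\ \ r\le_ly .\]
\end{definition}

The letters $w,k,r,G,B$ keep this meaning whenever a pattern is expanded.

\begin{lemma}\label{par}
$P[i]$ is a pattern. We have $p_l(r_{h+1})=p_l(w)_h$ for $l<k$, and $p_l(y_h)=p_l(y)_h$ in all other cases.
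\end{lemma}

\begin{proof}
For $l\le k$, (\ref{pat}) gives two facts. If $g\in G$, then $g<_lw$ iff $g<_lr$. If $z\in B$ and $z<_{l-1}w$, then $r\le_lz$. Transitivity follows from the first fact.

To check (\ref{pat}), let $u<_ly_h$ and $u<v<_{l-1}y_h$, where $u,v$ are not both in $G\cup B_h$. If $v=z_h\in B_h$, then $u$ is in an earlier copy. So $r\le_ly$, hence $r\le_lz$ and $u<_lv$.

Otherwise $v=z_{h'}\in B_{h'}$ with $h'<h$. Then $l\le k$, $z<_{l-1}w$ and $r\le_{l-1}y$, so $r\le_lz$. If $u\in G$, then $u<_lr\le_lz$. If $u$ is a copy of $x\in B$, then $l<k$ and $x<_lw$. This gives $u<_lv$ by (\ref{pat}) when $u\in B_{h'}$, and by definition when $u$ is earlier.

The description of parents is read off from the definition.
\end{proof}

Counting predecessors shows that the $l$-th entry of $y_h$ is that of $y$, increased by $h$ times the difference of the $l$-th entries of $w$ and $r$ when $l<k$ and $r\le_ly$. So $P[i]$ is the expansion of the Bashicu matrix system \cite[Definition 1.1]{Hu}.

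Suppose that no infinite sequence of expansions starts from $P$. Put $o(\emptyset)=0$ and $o(P)=\sup_i(o(P[i])+1)$. Theorem \ref{wf}, whose proof does not use section \ref{upper}, shows that $o(A)$ is defined.

As in \cite{Hu}, the matrices reachable from $P$ form a notation system of type $o(P)$ under the lexicographic order. Indeed $P[0]=P^-$ and $P[i]$ is an initial segment of $P[i+1]$, so reachability is linear by induction on $o(P)$. Expansion lowers a matrix lexicographically. The system is computable: to test $Q$, expand repeatedly with $i$ larger than the length of $Q$ until the result is lexicographically at most $Q$, and check for equality.

\subsection{Marked points}

Let $k_j=n+1$ for $1\le j\le e$, and $k_j=1$ for $j>e$.

\begin{definition}
A \emph{typed pattern} gives each point a natural number, its \emph{type}. Points of positive type are \emph{marked}; there are none when $e=0$. The \emph{anchor} of $y$ is the last $x\le_0y$ of type $0$. If $y$ has type $j>0$, we require:
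\begin{enumerate}
\item $p_0(y)$ exists and has type $j-1$;
\item $p_l(y)$ is the anchor of $y$ for $1\le l\le k_j$, and is undefined for $l>k_j$;
\item there is no $z$ with $y<_1z$.
\end{enumerate}
\end{definition}

Copies keep their types. By Lemma \ref{par} expansions of typed patterns are typed, since $r$ is unmarked when $k>0$.

The patterns $A[i]$ are initial segments of an infinite $<_0$-chain
\[A_\infty:\quad s_1,\dots,s_m,q_0,q_1,q_2,\dots\]
with $s_1<_{n+1}\dots<_{n+1}s_m<_{n+1}q_0$. If $e=0$, then $s_h<_{n+1}q_j$ and $q_j<_nq_{j+1}$ for all $h,j$. If $e>0$, we give $q_j$ the type $j$; its anchor is $q_0$. The $s_h$ have type $0$. In sections \ref{upper} and \ref{lower} all patterns are typed.

\section{Upper bounds}\label{upper}

Fix a proof of $\WO(\prec)$ in $\TB+\psi$. This theory is true, so we may identify the elements of the field of $\prec$ with ordinals.

\subsection{Classes of formulas}

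Formulas are built with $\neg,\lor,\exists$. In this section $\Sigma^1_0$ means arithmetical. The class $\Sigma^1_{l+1}$ consists of $\Sigma^1_l$ and the formulas $\exists\vec v\,\neg\sigma$ with $\sigma\in\Sigma^1_l$, where $\vec v$ is a possibly empty list of number and set variables. The $\Pi^1_l$-formulas are the negations of $\Sigma^1_l$-formulas. A set $W$ codes the family of its columns $(W)_a=\{u:\langle a,u\rangle\in W\}$.

Fix a finite set $\Phi_0$ such that $\ACA$ proves, for $1\le l\le n+1$: $W$ is a $\beta_l$-model iff every true $\Sigma^1_l$-formula of $\Phi_0$ with parameters in $W$ holds in $W$. Universal formulas suffice, together with the existence statements for joins, Turing jumps and relatively computable sets. Let $\beta_l(W)$ be the latter condition, put in $\Pi^1_l$ form by pure logic. Let $\beta_0(W)$ be trivially true.

Over $\ACA$, $\BI$ is equivalent to $\omega$-model reflection \cite[VIII.5.4]{Si}. True $\Pi^1_{n+1}$-formulas hold in all $\beta_n$-models containing their parameters. So we may assume that our proof uses only $\TB(n,m,0)+\psi$ and, if $e>0$, the closures of finitely many formulas
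\begin{equation}\label{rho}
\varphi(Z,v)\to\exists W\,\bigl(Z\in W\land\beta_{k_j-1}(W)\land\varphi^W(Z,v)\bigr)
\end{equation}
with $\varphi\in\Pi^1_{n+j}$ and $j\ge2$. Put each in $\Sigma^1_{n+j}$ form and call it an \emph{instance of type $j$}.

Let $\lambda(Z,W)$ be the $\Sigma^1_n$ form of $\neg(Z\in W\land\beta_n(W))$. Write $\beta_{n+1}(W)$ as $\forall\vec v\,\chi(W,\vec v)$ with $\chi\in\Sigma^1_n$. Let $\Phi$ be a finite set, closed under subformulas, that contains $\Phi_0$, $\lambda$, $\chi$ and the instances. Let $d\ge1$ bound the quantifier depth of its members.

For families $F\subset F'$ of subsets of one structure for arithmetic, write $F\prec_lF'$ if the $\Sigma^1_l$-formulas of $\Phi$ are absolute between them. So $\prec_0$ is inclusion. If $F\prec_lF'$, then the $\Sigma^1_{l+1}$-formulas of $\Phi$ persist upwards from $F$ to $F'$. If moreover $X\in F'$ codes $F$, then $F'\models\beta_l(X)$. Both facts are purely logical.

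\subsection{The theory of a pattern}

Let $\mathfrak N$ be $\mathbb N$ with all its functions and relations. Let $T_\emptyset$ be the theory of $\mathfrak N$ with a new predicate $Y$ and the axiom that $Y$ is a final segment of $\prec$ without a least element.

Each point $x$ gets a unary predicate $X_x$, and a predicate $S_{x,\varphi}$ for each $\varphi\in\Phi\cap\Sigma^1_n$. Let $F_x$ be the family of columns of $X_x$. The columns with indices $\langle c,b\rangle$, for a fixed $c$, form \emph{slot $c$}. Let $\varphi^z_x(\vec v)$ be the first order formula saying that $\varphi$ holds in $F_z$, its set parameters being given as indices of columns of $X_x$. Put $\varphi^x=\varphi^x_x$.

Let $p(x)=p_0(x)$, or a new least point $\bot$ if $x$ has no ancestor. Let $\Delta_\bot$ be the class of quantifier-free formulas in the language of $T_\emptyset$. Let $\Delta_x$ consist of the Boolean combinations of atomic formulas in $X_x,S_{x,\varphi}$ and of formulas $\exists\vec u\,\delta$ with $\delta\in\Delta_{p(x)}$, where $\vec u$ may be empty. These classes are closed under subformulas and grow by one quantifier block at each step along $<_0$.

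A \emph{label} of $x$ is a finite list of formulas $\delta_0(b,u),\delta_1(b,u),\dots$ from $\Delta_{p(x)}$. If $p(x)\ne\bot$, the list must contain the formula
\begin{equation}\label{sharp}
(b=0\land X_{p(x)}(u))\lor(b>0\land X_{p(x)}(\langle b-1,u\rangle)).
\end{equation}

\begin{definition}
Let $P$ be a pattern with last point $w$ and a label at each point. Below, $a,\vec a$ range over numerals. The theory $T_P$ is $T_\emptyset$ together with the following axioms.
\begin{description}
\item[(T1)] $\forall b,u\,\bigl(u\in(X_w)_{\langle c,b\rangle}\leftrightarrow\delta_c(b,u)\bigr)$ for each $\delta_c$ in the label of $w$, and $\forall\vec v\,\bigl(S_{w,\varphi}(\vec v)\leftrightarrow\varphi^w(\vec v)\bigr)$.
\item[(T2)] $\forall\vec v\,\delta(\vec v)$, whenever $\delta\in\Delta_{p(w)}$ and $T_{P^-}\vdash\delta(\vec a)$ for all $\vec a$.
\item[(T3)] $\varphi^z_x(\vec a)\leftrightarrow\varphi^x(\vec a)$, whenever $l\ge1$, $\varphi\in\Phi\cap\Sigma^1_l$, $x<_lw$ and $x<z\le_{l-1}w$.
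\item[(T4)] If $w$ has type $1$ and anchor $x$: the sentences $S_{x,\exists v\varphi}(\vec a)\to\exists v\,S_{x,\varphi}(\vec a,v)$ for $\exists v\varphi\in\Phi\cap\Sigma^1_n$, with $v$ of either sort, and the sentences $\exists v\,\neg S_{x,\lambda}(a,v)$.
\item[(T5)] If $w$ has type $j\ge2$ and anchor $x$: $\rho^x(\vec a)$ for each instance $\rho$ of type $j$.
\end{description}
\end{definition}

The axioms (T3)--(T5) concern numerals only. Later points generalize them, as far as their complexity permits.

\begin{lemma}[Inheritance]\label{inh}
Let $x$ be $\bot$ or an ancestor of $w$, let $x\le y<w$, and let $\delta\in\Delta_x$. If $T_{P|y}\vdash\delta(\vec a)$ for all $\vec a$, then $T_P\vdash\forall\vec v\,\delta$. Here $P|\bot=\emptyset$.
\end{lemma}

\begin{proof}
For every $z>y$ we have $\Delta_x\subset\Delta_{p(z)}$ by (\ref{pat}). Apply (T2) at each such $z$ in turn.
\end{proof}

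In particular $T_P$ proves the slot equations in (T1) for all ancestors of $w$. By (\ref{sharp}) it proves $F_x\cup\{X_x\}\subset F_z$ for $x<_0z\le_0w$, with indices given by functions of $\mathfrak N$.

\begin{lemma}[Elementarity]\label{ele}
Let $l\ge1$, $x<_ly$, $x<z<_{l-1}y$ and $y<_0w$. If there are at least $d$ steps along $<_0$ from $z$ to $y$, then $T_P\vdash F_x\prec_lF_z$.
\end{lemma}

\begin{proof}
The formulas $\varphi^z_x\leftrightarrow\varphi^x$ are in $\Delta_y$. Use (T3) at $y$ and Inheritance.
\end{proof}

\begin{lemma}[Copying]\label{cop}
Label $P[i]$ by copying the labels of $P^-$, where the labels of $r_1,\dots,r_i$ may be extended by further formulas. Then $T_{P[i]}$ proves $T_{P^-}$, with the predicates of each $x$ renamed to those of $x_i$.
\end{lemma}

\begin{proof}
We show by induction on $y\in B$ that $T_{P[i]|y_i}$ proves the renamed $T_{P|y}$. The renamed axioms other than (T2) are themselves axioms at $y_i$. For $y\ne r$, (T2) follows from IH, because renaming maps $\Delta_{p(y)}$ into $\Delta_{p(y_i)}$. For $y=r$ it follows from Inheritance with $x=p(r)$.
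\end{proof}

\subsection{Consistency}

\begin{lemma}\label{con}
Let $P$ be labelled, with $o(P)$ defined. If $\alpha,\beta$ are in the field of $\prec$ and $\alpha+\omega^{1+o(P)}\le\beta$, then $T_P+\neg Y(\alpha)+Y(\beta)$ is consistent.
\end{lemma}

\begin{proof}
We use induction on $o(P)$, for all labellings and all $\alpha,\beta$. Let $\sigma$ be $\neg Y(\alpha)\land Y(\beta)$. Note that (T1) can always be met by defining the predicates of $w$.

\medskip\noindent
\textbf{Case 1}. $P$ is empty, or $w$ has no ancestor.

Let $\alpha_h=\alpha+h$ in the first event and $\alpha_h=\alpha+\omega^{1+o(P^-)}\cdot h$ in the second. Take $K\succ\mathfrak N$ with a nonstandard element $c$, and put
\[Y=\{v\in K: v\succeq\alpha_{c-j}\text{ for some }j\in\mathbb N\}.\]
This is a model of $T_\emptyset+\sigma$. It remains to check (T2).

Let $\delta$ be as there. Let $\delta'(\vec v,h)$ result from $\delta$ by replacing each atom $Y(t)$ with $t\succeq\alpha_{h+1}$. By IH, $T_{P^-}+\neg Y(\alpha_h)+Y(\alpha_{h+1})$ is consistent. Hence $\mathfrak N$ satisfies: $\delta'(\vec v,h)$ holds whenever none of these terms $t(\vec v)$ lies strictly between $\alpha_h$ and $\alpha_{h+1}$. So does $K$.

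Given $\vec v\in K$, choose $j\in\mathbb N$ so that all values $t(\vec v)\in Y$ are $\succeq\alpha_{c-j}$. Taking $h=c-j-1$ gives $\delta(\vec v)$.

\medskip\noindent
\textbf{Case 2}. $k=0$.

There are no axioms (T3)--(T5). Label $P[i]$ by copying, and put $\Delta=\Delta_{p(r)}$. Let $U_i$ consist of the sentences $\forall\vec v\,\delta$ with $\delta\in\Delta$ all of whose numerical instances are provable in $T_{P[i]}$. By Inheritance, $T_{P[i]}\vdash U_h$ for $h<i$. So $U=T_\emptyset+\sigma+\bigcup_iU_i$ is consistent by IH.

The theory $U$ is preserved by unions of $\Delta$-elementary chains. Hence it has an existentially closed model $K$: if a formula $\exists\vec u\,\delta$, with $\delta\in\Delta$ and parameters in $K$, holds in a $\Delta$-elementary extension satisfying $U$, then it holds in $K$.

Let $\Theta$ be the set of $\theta\in\Delta_r$ all of whose numerical instances are provable in $T_{P^-}$. We claim that $U$, the $\Delta$-diagram of $K$, and the sentences $\theta(\vec c)$ for $\theta\in\Theta$ and $\vec c\in K$ are jointly consistent.

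A finite part follows from
\[T_\emptyset+U_0+\dots+U_{i-1}+\delta(\vec c)+\theta(\vec c),\]
where $\theta\in\Theta$, $\delta\in\Delta$ and $K\models\delta(\vec c)$. Then $\forall\vec v\,\neg\delta\notin U_i$. So $T_{P[i]}+\delta(\vec a)$ has a model for some numerals $\vec a$. Read $\vec c$ as $\vec a$, and the predicates of $r$ as those of $r_i$. By Copying this model satisfies the finite part, which proves the claim.

Let $K'$ be a model given by the claim, and restrict its predicates of $r$ to $K$. As $K$ is existentially closed, all $\Delta_r$-formulas are absolute between $K$ and $K'$. Hence $K\models\forall\vec v\,\theta$ for $\theta\in\Theta$. This is (T2).

\medskip\noindent
\textbf{Case 3}. $k>0$.

By compactness it suffices to satisfy finitely many of the axioms (T3)--(T5), together with all the other axioms. Choose $t$ at least the length of the label of $r$, such that all set parameters of these finitely many axioms lie in slots below $t$.

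Label the expansions by copying, with one change. The label of $r_{h+1}$ is that of $r$, padded to length $t$ by the formulas $u\in(X_{r_0})_{\langle c,b\rangle}$ at the positions $c$, and followed by the $h$-th copy of the label of $w$.

Take a large $I$ and, by IH, a model $K$ of $T_{P[I]}+\sigma$. In $K$ all the $X_{r_h}$ agree on the slots below $t$. Put $w_i=r_{i+1}$. For $d<i<I-d-1$ define a structure $K_i$ on $K$ as follows. Read the predicates of each ancestor $x$ of $w$ as those of $x_i$. Obtain $X_w$ by permuting the slots of $X_{r_{i+1}}$ so that its slot equations hold; thus $F_w=F_{w_i}$. Define $S_{w,\varphi}$ by (T1). By Copying and Inheritance, $K_i$ satisfies (T2).

It now suffices to show that each of the chosen axioms fails in $K_i$ for at most one $i$.

\emph{Axioms} (T3). Let $x<_lw$ and $x<z\le_{l-1}w$ with $l\ge1$, and let $i<I-d-1$. Suppose first that $(x,l)\ne(r,k)$. Then $l<k$ or $x\in G$. So $x_i<_lr_{I-1}$ and $z_i<_{l-1}r_{I-1}$, and Elementarity gives $F_{x_i}\prec_lF_{z_i}$. The axiom holds.

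Apply this with $l=k-1$, or use inclusion if $k=1$. For $r<z\le_{k-1}w$ we get
\begin{equation}\label{chain}
F_{r_i}\prec_{k-1}F_{z_i}\prec_{k-1}F_{r_{i+1}}.
\end{equation}
Now let $(x,l)=(r,k)$. The parameters of $\varphi$ do not depend on $i$, and $\varphi$ persists upwards along (\ref{chain}). So the axiom can fail only if $\varphi$ is false in $F_{r_i}$ and true in $F_{r_{i+1}}$. This happens at most once.

\emph{Axioms} (T4). Here $r$ is the anchor of $w$ and $k=n+1$. Take a function $\iota$ of $\mathfrak N$ that fixes the indices in slots below $t$, such that $T_{P[I]|r_i}$ proves $(X_{r_i})_{\iota v}=(X_{r_1})_v$. On tuples, let $\iota$ act on the set indices only. Since $r_1<_nr_i$, the axioms (T1) and (T3) at $r_i$ give all numerical instances of
\begin{equation}\label{S1}
S_{r_i,\varphi}(\iota\vec v)\leftrightarrow\varphi^{r_1}(\vec v)\qquad(\varphi\in\Phi\cap\Sigma^1_n).
\end{equation}
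As $i>d$, this formula is in $\Delta_{r_i}$. So it holds for all $\vec v\in K$.

We have $\iota\vec a=\vec a$. If $S_{r_i,\exists v\varphi}(\vec a)$ holds, then $\exists v\varphi$ has a witness over $F_{r_1}$, and (\ref{S1}) gives $\exists v\,S_{r_i,\varphi}(\vec a,v)$. Moreover, by (\ref{chain}), $F_{r_1}$ satisfies $(X_{r_1})_a\in X_{r_0}\land\beta_n(X_{r_0})$. So (\ref{S1}) gives $\exists v\,\neg S_{r_i,\lambda}(a,v)$. Thus (T4) never fails.

\emph{Axioms} (T5). Here $r$ is the anchor of $w$ and $k=k_j$. If (\ref{rho}) fails in $F_{r_i}$, then its premise $\varphi$ holds there. By (\ref{chain}), $W=X_{r_i}$ witnesses its conclusion in every later $F_{r_{i'}}$.
\end{proof}

\subsection{Proof of Theorem \ref{up}}

Suppose that $\beta=\omega^{1+o(A)}$ is in the field of $\prec$. Let $D\subset\mathbb N$ witness $\psi$. Consider the formulas $\delta(b,u)$ in the language of arithmetic with $D$, $Y$ and the $X_x$ for $x\in A_\infty$. There are countably many, and each is in $\Delta_y$ for all late $y$. So we can label $A_\infty$ in such a way that each occurs in some label.

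By Lemma \ref{con} and compactness, there is a model $K$ of $Y(\beta)$ and of all sentences provable in $T_{A[i]}$ for every large $i$. Let $\mathcal V=\bigcup_xF_x$. By the choice of labels, $\mathcal V$ contains $D$ and $Y$ and is closed under arithmetical definitions. Each numerical instance of
\[\delta(b,0)\land\forall u\,(\delta(b,u)\to\delta(b,u+1))\to\delta(b,v)\]
is provable, so Inheritance gives induction. Therefore
\begin{equation}\label{mod}
(K,\mathcal V)\models\ACA+\psi+\neg\WO(\prec).
\end{equation}

Let $e=0$. Elementarity gives $F_{q_j}\prec_nF_{q_{j+1}}$ and $F_{s_h}\prec_{n+1}F_{q_j}$ for all $j,h$. Taking the union, we get $F_{q_j}\prec_n\mathcal V$ and then $F_{s_h}\prec_{n+1}\mathcal V$. So $(K,\mathcal V)\models\TB$, contradicting (\ref{mod}).

Let $e>0$, and put $F=F_{q_0}$. Elementarity gives $F\prec_1F_{q_j}$ for all $j$, so $\mathcal V\models\beta_1(X_{q_0})$. Hence (\ref{mod}) holds for $(K,F)$ too. We show that $(K,F)$ satisfies the remaining axioms of our proof, which is again a contradiction.

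For $j\ge2$, the theory $T_{A_\infty|q_j}$ proves
\begin{equation}\label{S2}
\forall\vec v\,\bigl(S_{q_0,\varphi}(\vec v)\leftrightarrow\varphi^{q_0}(\vec v)\bigr)\qquad(\varphi\in\Phi\cap\Sigma^1_n).
\end{equation}
Indeed, Tarski's conditions on $S_{q_0}$ for atomic formulas, $\neg$, $\lor$ and the introduction of $\exists$ are quantifier-free. They are inherited from (T1) at $q_0$. The remaining condition for $\exists$ is in $\Delta_{q_1}$, and is inherited from (T4) at $q_1$. Now (\ref{S2}) follows by induction on $\varphi$.

The formula $\exists v\,\neg S_{q_0,\lambda}(u,v)$ is likewise inherited from $q_1$. By (\ref{S2}), $F$ satisfies that every set belongs to a $\beta_n$-model.

Let $c\in\mathbb N$ be an index of $X_{s_h}$ in $X_{q_0}$. Since $s_h<_{n+1}q_0$, the axioms (T3) and (T1) at $q_0$ give $S_{q_0,\chi}(c,\vec a)$ for all $\vec a$. By Inheritance and (\ref{S2}), $F\models\beta_{n+1}(X_{s_h})$. Also $X_{s_h}\in F_{s_{h+1}}$ for $h<m$.

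Finally let $\rho$ be an instance of type $j$. It has at most $j$ quantifier blocks in front of a $\Sigma^1_n$-formula. Replacing that formula by its $S_{q_0}$-predicate turns $\rho^{q_0}$ into a formula $\rho^*\in\Delta_{q_j}$. By (T5) and (\ref{S2}), $T_{A_\infty|q_j}$ proves all numerical instances of $\rho^*$. By Inheritance and (\ref{S2}) again, $F$ satisfies the closure of $\rho$. \qed

\section{Well-foundedness}\label{lower}

Fix a standard bound on the types. Until subsection \ref{wfproof} we argue in $\ACA$, with variables ranging over the patterns that obey this bound. We adjoin $\bot$ to each pattern, as a point of type $0$ and as the $0$-parent of the points that had none. Expansions are still computed without $\bot$.

\subsection{Realizations}

A \emph{model} is now a coded $\omega$-model of $\ACA$ together with its full satisfaction class. The assertion $M\models\varphi(Z)$ includes $Z\in M$, and is arithmetical. Let $\pi_j(c,Z,N)$ be a universal $\Pi^1_{n+j}$-formula.

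Let $\Diamond\varphi$ say that $\ACA+\varphi$ is consistent, when number parameters are replaced by numerals and set parameters by constants with their atomic diagrams. This is arithmetical in the parameters. If $\ACA\vdash\varphi\to\varphi'$ and $\varphi'$ has no new parameters, then $\ACA\vdash\Diamond\varphi\to\Diamond\varphi'$.

We shall assign models $M_y$ to the points of a branch, \emph{always giving a marked point the model of its anchor}. For $y$ of type $j$ we use two formulas, to be evaluated in $M_y$.
\begin{itemize}
\item Let $j=0$. Then $\low_y$ is the conjunction of $\beta_l(M_{p_l(y)})$ over $l\le n$, and $\high_y$ is $\beta_{n+1}(M_{p_{n+1}(y)})$. Conjuncts with an undefined parent are omitted. The conjunct with $l=0$ only requires $M_{p_0(y)}\in M_y$.
\item Let $j>0$. Then $\low_y$ is trivial, and $\high_y$ says that every true $\pi_j(c,Z,N)$ holds in a model $M$ with $\beta_{k_j-1}(M)$.
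\end{itemize}
In both cases $\low_y$ is $\Pi^1_n$ and $\high_y$ is $\Pi^1_{n+j+1}$.

A \emph{segment} is an interval $s=[x,z]$ with $x\le_0z$. Its \emph{branch} is $\{y:x\le_0y\le_0z\}$. Its \emph{links} are the pairs $(y,l)$ with $y\in s$ and $p_l(y)$ defined, where only $l=n+1$ is admitted for $y=x$. A link is \emph{external} if $p_l(y)$ precedes the anchor of $x$. Every other link leads into $s$ or to that anchor.

The \emph{shape} of $s$ records its length, its types, its links, and the targets of the links that are not external. A \emph{parameter list} $N$ for $s$ supplies a model $M_{p_l(y)}$ for each external link.

\begin{definition}
Let $s$ begin with a point $x$ of type $j$. A \emph{realization of $s$ over $N$} assigns models to the branch of $s$ so that, for each $y$ on the branch:
\begin{description}
\item[(R1)] $M_y\models\high_y$, and $M_y\models\low_y$ if $y\ne x$;
\item[(R2)] if $y'$ is the next point on the branch, then $M_y\models\side_{[y,y')}(N')$, where the list $N'$ is read off from $N$ and the assigned models.
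\end{description}
Write $R_s(N;\theta)$ for `$s$ has a realization over $N$ whose first model satisfies $\theta$'. Then $\side_s(N)$ is the $\Pi^1_{n+j+1}$-formula
\[\forall c\,\forall Z\,\bigl[\pi_j(c,Z,N)\to\Diamond R_s(N;\pi_j(c,Z,N))\bigr].\]
A realization of a pattern is a realization of the whole segment starting at $\bot$.
\end{definition}

The definition refers to itself only through G\"odel numbers, under $\Diamond$. So the diagonal lemma provides an arithmetical formula for being a realization. Both this formula and $\side_s$ depend only on the shape of $s$. By universality, each $\Pi^1_{n+j}$-formula $\theta$, with parameters, satisfies
\begin{equation}\label{use}
M\models\side_s(N)\land\theta\ \Longrightarrow\ \Diamond R_s(N;\theta).
\end{equation}
When we use (\ref{use}), we tacitly include in $\theta$ the arithmetical facts that say how the shapes and parameter lists involved are read off from one another.

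\subsection{Deletion and expansion}

\begin{lemma}[Deletion]\label{del}
Let $\xi$ be a $\Sigma^1_1$-formula without set parameters. If $P\ne\emptyset$ has a realization with $M_\bot\models\xi$, then $\Diamond(P^-$ has a realization with $M_\bot\models\xi)$.
\end{lemma}

\begin{proof}
Let $x=p_0(w)$ have type $j$ and anchor $q$, and let $s=[x,w)$. By (R2), $M_x\models\side_s(N)$ for the appropriate $N$. The models of the ancestors of $q$ belong to $M_x$. With them as parameters, let $\theta$ be the conjunction of the following:
\begin{enumerate}
\item (R1) and (R2) at the ancestors of $q$;
\item $M_\bot\models\xi$ if $q\ne\bot$; if $q=\bot$, the matrix of $\xi$, with a witness as a further parameter;
\item $\low_q$;
\item $\high_y$ and the side formula of (R2) at $y$, for $q\le_0y<_0x$.
\end{enumerate}
The first two items are arithmetical and the third is $\Pi^1_n$. The points in the fourth have types below $j$. So $\theta$ is $\Pi^1_{n+j}$, and (\ref{use}) gives $\Diamond R_s(N;\theta)$.

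Provably, a realization of $s$ whose first model satisfies $\theta$ combines with the parameters of $\theta$ to give the required realization of $P^-$.
\end{proof}

\begin{lemma}[Expansion]\label{expa}
Suppose that $P$ is realized and $p_0(w)\ne\bot$. For every $i$, the pattern $P[i]|r_i$ has a realization that keeps the models of the ancestors of $r$ and assigns $M_r$ to $r_i$.
\end{lemma}

\begin{proof}
\textbf{Case 1}. $k=0$.

Let $x=p_0(r)$ have type $j$. Let $s(i)=[x,r_i)$, with parameter list $N_i$. Since $r_i$ has the same parents as $r$, we only need $M_x\models\side_{s(i)}(N_i)$. We prove this arithmetical statement by induction on $i$. For $i=0$ it is (R2).

Assume it for $i$, and let $M_x\models\pi_j(c,Z,N_{i+1})$. Then $M_x$ satisfies the $\Pi^1_{n+j+1}$-formula
\[\eta:\equiv\pi_j(c,Z,N_{i+1})\land\high_x\land\side_{s(i)}(N_i).\]
By (R2), $M_r$ satisfies the side formula of $B=[r,w)$, which has the same shape and parameter list as $B_i$. We apply (\ref{use}) to it.

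If $r$ is marked, it has type $j+1$ and $M_r=M_x$; take $\theta:\equiv\eta$. If $r$ is unmarked, take the $\Pi^1_n$-formula $\theta:\equiv(M_x\models\eta)\land\low_r$, with $M_x$ as a parameter.

The branch of $s(i+1)$ consists of $x$ followed by the branch of $B_i$. So in both cases a realization of $B_i$ whose first model satisfies $\theta$ yields a realization of $s(i+1)$ whose first model satisfies $\pi_j(c,Z,N_{i+1})$. We obtain $\Diamond R_{s(i+1)}(N_{i+1};\pi_j(c,Z,N_{i+1}))$, as required.

\medskip\noindent
\textbf{Case 2}. $k>0$.

Keep the models of the ancestors of $r$ fixed. A \emph{block} is an assignment of models $M'_y$ to the points $r\le_0y<_0w$ that satisfies (R1), including $\low_r$, and (R2) at these points. Being a block is arithmetical. A block \emph{fits under} a model $M$ if its models belong to $M$ and $M\models\beta_l(M'_{p_l(w)})$ for all $l<k$. An \emph{$i$-chain under $M$} is a sequence of $i$ blocks, each fitting under the first model of the next, and the last fitting under $M$.

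Evaluated in $M$, the statement that a given sequence is an $i$-chain under $M$ is $\Pi^1_{k-1}$. Its other parameters lie in $M_r$.

An $i$-chain under $M_r$ gives the required realization: use its blocks for $B_0,\dots,B_{i-1}$, and $M_r$ for $r_i$. Indeed, by Lemma \ref{par} the only changed parents are $p_l(r_h)$ for $h>0$ and $l<k$. Here $l\le n$, so the side formulas and $\high_{r_h}$ are unchanged. Fitting supplies the new conjuncts of $\low_{r_h}$.

We show by arithmetical induction that $M_r$ contains an $i$-chain under $M_r$ for every $i$. The case $i=0$ is trivial. Let $C$ be such a chain.

Suppose that $w$ is unmarked. The given block fits under $M_w$, so appending it to $C$ gives an $(i+1)$-chain under $M_w$. The existence of such a chain is a $\Sigma^1_k$-statement in $M_w$. Since $M_w\models\beta_k(M_r)$, it holds in $M_r$.

Suppose that $w$ has type $j>0$. Then $r$ is its anchor and $k=k_j$. A block is now a single model that satisfies $\low_r$ and the high and side formulas of points of types $0,\dots,j-1$. These formulas, together with `$C$ is an $i$-chain under the universe', form a $\Pi^1_{n+j}$-statement true in $M_r$. By $\high_w$ it holds in a model $M'$ with $M_r\models\beta_{k-1}(M')$. Then $C$ followed by $M'$ is an $(i+1)$-chain under $M_r$.
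\end{proof}

\subsection{Proof of Theorem \ref{wf}}\label{wfproof}

Fix $i$, and let the bound on types cover $A[i]$. Let $\xi(P)$ say that an infinite sequence of expansions starts from $P$. Let $\sigma$ say that some $P$ has a realization with $M_\bot\models\xi(P)$.

Argue in $\ACA+\sigma$, and take such a $P$. For some $h$ we have $M_\bot\models\xi(P[h])$. Now $P[h]=Q^-$, where $Q=P$ if $p_0(w)=\bot$, and $Q=P[h+1]|r_{h+1}$ otherwise. In the second case Expansion realizes $Q$ with the same $M_\bot$. So in both cases Deletion gives $\Diamond\sigma$. Thus $\ACA+\sigma$ proves its own consistency, and by G\"odel's theorem $\ACA\vdash\neg\sigma$.

Now argue in $\TB$ and assume $\xi(A[i])$. It suffices to derive $\sigma$. Every coded $\omega$-model has a full satisfaction class, and a $\beta_1$-model that contains the former contains the latter. Let $M_{s_h}=W_h$. Choose a model $M_\bot\models\xi(A[i])$. If $m>0$, choose it inside $W_1$, which is possible because its existence is $\Sigma^1_1$.

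If $e=0$, let $M_{q_0}\in M_{q_1}\in\cdots$ be $\beta_n$-models containing the earlier models. If $e>0$, the finitely many formulas $\low_{q_0}$ and $\high_{q_j}$ are true by the axioms of $\TB$. By $\omega$-model reflection they hold in one model $M_{q_0}$. In both cases (R1) is satisfied.

Since $A[i]$ is a $<_0$-chain, each segment in (R2) is a single point $y$. If $M_y\models\pi_j(c,Z,N)$, then $M_y$ itself witnesses the $\Sigma^1_1$-statement $R_{\{y\}}(N;\pi_j(c,Z,N))$. A true $\Sigma^1_1$-statement holds in some model, and is therefore consistent with $\ACA$ and the diagrams of its parameters. This gives (R2), and hence $\sigma$. \qed

\section{Comprehension and stability}\label{last}

\subsection{Proof of Proposition \ref{red}}

We use two equivalences over $\ACA$, from \cite[VII.7.4 and VII.7.6]{Si}. Strong $\Sigma^1_n$-dependent choice holds iff every set belongs to a $\beta_n$-model. $\Sigma^1_{n+1}$-dependent choice holds iff $\Pi^1_{n+2}$-formulas reflect to $\beta_n$-models.

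\medskip\noindent
\emph{$\TZ\subset\TK$.} The theory $\KP\ell^r$ proves $\Pi^1_1\CA_0$, collapses well-founded relations, and turns $\Sigma^1_{l+1}$-formulas into $\Sigma_l$-formulas for $l\ge1$, see \cite{Ja}. So $\TK$ proves $\Pi^1_n\CA_0$, and Foundation gives $\BI$. Collection gives $\Delta_n$-Separation and hence $\Delta^1_{n+1}$-comprehension. If $Z\in M_h$, then $J(Z)$ is definable over $M_h$. So it is a set, and it belongs to $M_{h+1}$ if $h<m$. Hence $J^m(\emptyset)$ exists.

\medskip\noindent
\emph{$\TK\subset\TB$.} Interpret sets by well-founded trees \cite[VII.3]{Si}. Over $\mathsf{ATR}_0$ this preserves second order formulas, and turns $\Sigma_l$-formulas into $\Sigma^1_{l+1}$-formulas for $l\ge1$. Over $\Pi^1_1\CA_0$ it validates $\KP\ell^r$. Separation, Foundation and Collection follow from $\Pi^1_n$-comprehension, $\BI$ and $\Sigma^1_{n+1}$-choice, respectively.

Let $M_h$ be represented by the join of the well-founded trees in $W_h$. It is the universe of sets as interpreted in $W_h$, so it is transitive and $M_h\prec_{\Sigma_n}V$. The join is arithmetical in $W_h$, so $M_h\in M_{h+1}$.

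\medskip\noindent
\emph{From $\TZ$ to $\TB$.} We use the standard hull of singletons, cf.~\cite[section 3]{Su}. The passage to constructible sets for parameter-free comprehension goes back to H.~Friedman \cite{Fr}.

Work in a model of $\TZ$. Let $\mathcal L$ be the whole model if $n=1$, and the class of its constructible sets of numbers if $n\ge2$. By \cite[VII.4 and VII.5]{Si}, $\Sigma^1_2$-formulas are absolute for $\mathcal L$, and $\mathcal L$ satisfies $\Pi^1_n\CA_0$, as well as $\Delta^1_{n+1}$-comprehension if $e=2$. When $e>0$, $\BI$ passes to $\mathcal L$ because well-foundedness is absolute. By \cite[VII.6.9 and VII.6.16]{Si}, $\mathcal L$ satisfies strong $\Sigma^1_n$-dependent choice, and $\Sigma^1_{n+1}$-dependent choice if $e=2$. Thus $\mathcal L\models\TB(n,0,e)$.

In $\mathcal L$, $\Sigma^1_{n+1}$-formulas have $\Sigma^1_{n+1}$ uniformizations without new parameters. For $n=1$ this follows from Kond\^o's theorem \cite[VI.2]{Si}. For $n\ge2$ choose the $<_L$-least tuple of sets satisfying the $\Pi^1_n$ matrix. It exists by $\Pi^1_n$-comprehension on a countable initial segment of $<_L$. Its minimality is $\Sigma^1_{n+1}$ by $\Sigma^1_n$-choice, since being an enumeration of such a segment is $\Sigma^1_2$.

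Let $\upsilon(c,Z,U)$ uniformize a universal $\Sigma^1_{n+1}$-formula in the variable $U$. For $Z\in\mathcal L$ such that $J(Z)$ exists, put
\[H(Z)=\{\langle c,u\rangle:\mathcal L\models\exists U\,(\upsilon(c,Z,U)\land u\in U)\}.\]
Relativization to $\mathcal L$ preserves $\Sigma^1_{n+1}$. So $H(Z)$ exists and is many-one reducible to $J(Z)$. Its columns are the $\Sigma^1_{n+1}(Z)$ singletons of $\mathcal L$, and $Z$ is one of them. A $\Sigma^1_{n+1}$-condition with such parameters is again $\Sigma^1_{n+1}(Z)$. If it has a solution in $\mathcal L$, it therefore has one among the columns. By the Tarski--Vaught test, $H(Z)$ is $\Sigma^1_{n+1}$-elementary in $\mathcal L$.

We claim that $H(Z)\in\mathcal L$. Only $n\ge2$ needs proof. Then $H(Z)$ is a $\beta_1$-model of $\Pi^1_1\CA_0$ in which every set is constructible, since these assertions are $\Pi^1_3$. As the model is coded, the supremum $\gamma$ of its well-orderings exists. By absoluteness of the constructible hierarchy, its columns are exactly the sets of numbers in $L_\gamma$. By elementarity the definition of $H(Z)$ can be evaluated over these sets. So $H(Z)\in L_{\gamma+1}$, which proves the claim.

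Inductively, $W_h=H^h(\emptyset)$ exists and is reducible to $J^h(\emptyset)$ for $1\le h\le m$. Hence $\mathcal L\models\TB$. For $n=1$ this gives $\TB\subset\TZ$. In general, $\Sigma^1_3$-sentences pass from $\mathcal L$ to the whole model. \qed

\subsection{Proof of Theorem \ref{main}}

Let $\alpha=o(A)=\sup_io(A[i])$. Consider the tree of finite sequences of expansions from $A[i]$. Its Kleene--Brouwer ordering is computable and has type at least $o(A[i])$. By Theorem \ref{wf} it is a provable well-ordering of $\TB$. So $|\TB|\ge\alpha$.

$\ACA$ proves that $\omega^X$ is well-ordered whenever $X$ is. So if $\TB$ had a provable well-ordering of type above $\alpha$, it would have one of type above $\omega^{1+\alpha}$. This contradicts Theorem \ref{up}. Hence $|\TB|=\alpha$.

Let $e\le2$. Proposition \ref{red} gives $|\TZ|=|\TK|=\alpha$. If $\TK\vdash\WO(\prec)$, then $\TK$ proves that $L_\Omega$ contains an isomorphism of $\prec$ with an ordinal. Hence $|\TK|_{\Sigma_1^\Omega}\ge\alpha$.

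Conversely, suppose that $\TK\vdash\theta^{L_\Omega}$ and $L_\alpha\not\models\theta$ for a $\Sigma_1$-sentence $\theta$. Let $\prec$ be computable of type $\alpha$. Let $\psi$ say that there are a coded $\omega$-model $\mathfrak A$ of $\KP\omega$ and an ordinal $a$ of $\mathfrak A$, such that $\mathfrak A\models\neg\theta^{L_a}$ and the predecessors of $a$ are isomorphic to $\prec$. This is a true $\Sigma^1_1$-sentence, as $L_\Omega$ shows.

Argue in $\TB+\psi$, with sets interpreted by trees, so that $\theta^{L_\Omega}$ holds. The well-founded part of $\mathfrak A$ is admissible by the Truncation Lemma \cite[II.8]{Ba}, so it includes $L_\Omega$. If $\prec$ were ill-founded, then $a$ would lie outside that part. In that case $(L_a)^{\mathfrak A}$ would be an end extension of $L_\Omega$ and would satisfy $\theta$. So $\prec$ is well-founded.

Thus $\TB+\psi$ proves $\WO(\prec)$. It therefore has a provable well-ordering of type $\omega^{1+\alpha+1}$, contradicting Theorem \ref{up}. \qed

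\end{document}
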